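\documentclass[runningheads,12pt]{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\sw}[1]{\overset{#1}{\Longrightarrow}}

\begin{document}

\title{Roses Grown by Hand: Simple Symmetric Venn Diagrams for 11 and Every Other Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Roses Grown by Hand}
\institute{}
\maketitle

\begin{abstract}
A Venn diagram is simple if no point lies on three of its curves, and symmetric if a rotation permutes its curves cyclically. Mamakani and Ruskey found simple symmetric diagrams with 11 curves by computer. We give a short proof that such a diagram exists, with no search and no machine verification. The only data to be checked are six swaps of four symbols. Like theirs, our diagram is monotone and has crosscut symmetry. Two further lemmas extend the construction to every odd prime.
\end{abstract}

\section{Introduction}

An \emph{$n$-Venn diagram} consists of $n$ simple closed plane curves, meeting in finitely many points, such that each choice of one side of every curve determines a non-empty connected region. It is \emph{simple} if no three curves share a point, and \emph{symmetric} if a rotation through $2\pi/n$ permutes the curves cyclically. It is \emph{monotone} if every region inside exactly $k$ curves borders one inside $k-1$ curves (when $k>0$) and one inside $k+1$ curves (when $k<n$).

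Symmetry forces $n$ to be prime \cite{He,WW}. Simple symmetric diagrams were drawn for $n=5$ by Gr\"unbaum \cite{Gr75}, and for $n=7$ by Gr\"unbaum \cite{Gr92} and Edwards \cite{Ed}. Griggs, Killian and Savage \cite{GKS} built symmetric diagrams for all primes, but these are far from simple. Mamakani and Ruskey settled the simple case for $n=11$ \cite{MR12} and $n=13$ \cite{MR14}. Recently Dzoba \cite{Dz} found non-monotone examples for $n=17$, $19$ and $23$. These last five cases all rest on objects found and checked by computer.

Sections 2 and 3 prove the theorem for $n=11$ by hand. Section 4, which is not needed for that proof, treats all odd primes. To our knowledge the general case was open.

Several ingredients are borrowed. The mirror-image sector with zig-zag ends in Lemma~\ref{lem:draw} is due to Mamakani and Ruskey \cite{MR12}, and we prove what we need about it. Our sweeps are a form of the crossing sequences used there, and of the rhombic strips of \cite{ACFKL,BBMMRV}. Building them by reflection follows the reflected Gray code and the usual inductive constructions of Venn diagrams (see \cite{BBMMRV}). Choosing a rotation of a word by the lengths of its blocks comes from \cite{GKS}, and grouping even blocks with an odd one comes from Eastman's comma-free codes \cite{Ea}. What we add is the observation that this grouping produces families of words that are easy to sweep.

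\section{Sweeps and crosscut symmetry}

We identify a binary word with the set of positions of its 1s. Juxtaposition denotes concatenation, $\varepsilon$ is the empty word, and a \emph{necklace} is a rotation class of non-constant words. Throughout,
\[
U=\{00,10,11\},\qquad P=\{10,11\},\qquad T=\{100,110\}.
\]

Given an ordering of the positions, call a set \emph{visible} if it forms an initial segment. A \emph{swap} of two adjacent entries destroys one visible set and creates another of the same size.

\begin{definition}
A \emph{sweep} of a family $F$ is a sequence of orderings, each one swap from the last, in which every member of $F$ is visible during exactly one interval of time and no other set is ever visible. A family of words of length $2j$ is \emph{sweepable} if it has a sweep between
\[
I=(1,2,\,3,4,\,\ldots,\,2j-1,2j)\quad\text{and}\quad J=(2j-1,2j,\,\ldots,\,3,4,\,1,2).
\]
\end{definition}

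A sweep may be run in either direction, and $\{\varepsilon\}$ is sweepable. Below, $\sw{F}$ denotes a sweep of $F$, and $\to$ moves one entry by successive swaps.

\begin{lemma}\label{lem:stack}
If $F_0,F_1,F_2\subseteq\{0,1\}^{2j}$ are sweepable, then so is $00F_0\cup10F_1\cup11F_2$. In particular, if $F$ is sweepable then so is $UF$.
\end{lemma}

\begin{proof}
With $I$ and $J$ taken on the positions $3,\ldots,2j+2$, perform
\[
(J,1,2)\sw{F_0}(I,1,2)\to(1,I,2)\sw{F_1}(1,J,2)\to(1,2,J)\sw{F_2}(1,2,I).
\]
The words $10\,1^{2j}$ and $11\,1^{2j}$ are visible from the start. Moving $1$ creates the other words $10s$ with $s$ visible in $I$, and moving $2$ creates the other words $11s$ with $s$ visible in $J$. So each of the three sweeps begins with its initial words in place, and it creates its remaining words once each.
\qed
\end{proof}

We recall three terms from \cite{MR12}. A \emph{crosscut} is an arc of one curve that crosses each other curve exactly once. A \emph{cluster} is a disc made of regions whose $n$ rotations partition all regions except the innermost and outermost. A symmetric diagram has \emph{crosscut symmetry} if some cluster meets one curve in a crosscut, and meets each other curve in an arc along which the list of curves crossed is a palindrome. Crossings on the boundary of the cluster are included in these lists.

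\begin{lemma}\label{lem:draw}
Let $n$ be an odd prime and let $H\subseteq\{0,1\}^{n-3}$ be sweepable. If $HT$ contains exactly one word from each necklace of length $n$, then there is a simple monotone symmetric $n$-Venn diagram with crosscut symmetry.
\end{lemma}

\begin{proof}
As in Lemma~\ref{lem:stack}, the following is a sweep of $HT\cup\{0^n,1^n\}$:
\begin{equation}\label{eq:sector}
\begin{split}
\pi=(n-2,J,n-1,n)&\sw{H}(n-2,I,n-1,n)\\
&\to(n-2,n-1,I,n)\sw{H}(n-2,n-1,J,n).
\end{split}
\end{equation}
Here we take the second sweep of $H$ to be the reverse of the first. Next swap the pairs of entries in $A$, and then those in $B$, where
\begin{align*}
A&=\{\{1,2\},\{3,4\},\ldots,\{n-2,n-1\}\},\\
B&=\{\{n,1\},\{2,3\},\ldots,\{n-3,n-2\}\}.
\end{align*}
This gives first $(n-1,n-2,\ldots,1,n)$ and then $\pi+1$, with labels added modulo $n$. These $n-1$ swaps create one set of each size $1,\ldots,n-1$, so they create exactly the non-constant words visible in $\pi+1$.

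Repeat the whole sequence with all labels increased by $1,2,\ldots,n-1$ in turn. We return to $\pi$, having created each rotation of each word of $HT$ once. Since $n$ is prime, every necklace has $n$ distinct words. Thus every non-constant word is created exactly once.

Now draw $n$ strands on concentric circular tracks, reading each ordering from the outside in and drawing each swap as a crossing. Let the $n$ repetitions be rotated copies of one sector of angle $2\pi/n$. Each strand closes up after one turn, and a point off the strands lies inside exactly those that are farther from the center along its ray. So the sets that occur on a ray are the visible ones. Each non-constant word therefore occupies one connected region, running from the crossing that creates it to the crossing that destroys it. The constant words occupy the outermost and innermost regions. This is a simple symmetric Venn diagram. It is monotone because a ray avoiding the crossings enters one more curve at each step inwards.

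The regions of $HT$ form a cluster between two zig-zags of crossings. Its crossings are, in order, $A-1$, $B-1$, those of \eqref{eq:sector}, $A$, and $B$, and each curve meets it in the arc between its first and last such crossing. We have $A-1=B$, while $B-1$ agrees with $A$ apart from the pairs $\{n-1,n\}$ and $\{n-2,n-1\}$. These two crossings and the middle step of \eqref{eq:sector} form a crosscut on curve $n-1$. Each other curve meets the same curves after the crosscut as before it, in reverse order.
\qed
\end{proof}

\section{A simple symmetric 11-Venn diagram}

A \emph{block} is a word $1^a0^b$ with $a,b\ge1$. A \emph{piece} is a concatenation of blocks in which the last block, and no other, has odd length. Divide words into \emph{pairs} of bits, starting from the left. A boundary between blocks falls after an odd number of bits exactly when it splits a pair $01$. Hence the pieces are the words of $PU^j0$ for $j\ge0$, and those of length 3 form $T$.

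A necklace splits uniquely into blocks. If its length is odd then some block is odd, and cutting after every odd block splits it uniquely into pieces. The number of pieces is odd.

\begin{theorem}\label{thm:11}
There is a simple monotone symmetric $11$-Venn diagram with crosscut symmetry.
\end{theorem}

\begin{proof}
A necklace of length 11 is either one piece, or three pieces of lengths $5,3,3$. So each necklace has exactly one word in
\[
PU^40\ \cup\ (PU0)\,T\,T.
\]
A word of $PU^40$ is uniquely $v\,t\,0^{2q}$ with $t\in T$: the factor $t$ starts at the last pair other than $00$. Rotating it to $0^{2q}\,v\,t$ gives a bijection onto $U^4T$, whose inverse moves the leading pairs $00$ to the end. Thus $HT$ represents each necklace once, where
\[
H=U^4\cup PU0T=00U^3\cup10UG\cup11UG,\qquad G=U^2\cup\{0100,0110\}.
\]
The eleven words of $G$ are swept by
\[
1234,\quad 2134,\quad 2314,\quad 3214,\quad 3124,\quad 3142,\quad 3412.
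\]
Indeed, $0000$, $1000$, $1100$, $1110$, $1111$ are visible at the start, and the six swaps create $0100$, $0110$, $0010$, $1010$, $1011$, $0011$. By Lemma~\ref{lem:stack}, the families $U^3$ and $UG$ are sweepable, and hence so is $H$. Now apply Lemma~\ref{lem:draw}.
\qed
\end{proof}

For comparison with \cite{MR12}, record a swap of the $i$th and $(i+1)$st entries as $i$. The first sweep in \eqref{eq:sector}, called $\alpha$ there, then unfolds to the following 84 terms. The proof makes no use of this list.
\begin{align*}
&3243\ 5432\ 4534\ 6543\ 5465\quad 765432\\
&565676\ 4567\ 565454\ 3456\ 343454\quad 876543\\
&565454\ 7654\ 565676\ 8765\ 787676
\end{align*}

\section{All odd primes}

Let $n=2m+3$ be prime. Call a word of length $n$ \emph{canonical} if it is a concatenation of pieces whose list of lengths is lexicographically greatest among its cyclic shifts. The lengths exceed 1 and have prime sum, so these shifts are distinct. Each necklace therefore has exactly one canonical word.

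The last piece of a canonical word starts at an odd position. As in Section 3, the word is uniquely $v\,t\,0^{2(m-r)}$, where $|v|=2r$ and $t\in T$ lies in the last piece. Changing $t$ within $T$ preserves the lengths of the pieces. Let $V_r$ be the set of words $v$ of length $2r$ that occur, and put
\begin{equation}\label{eq:H}
H_0=V_0=\{\varepsilon\},\qquad H_r=00H_{r-1}\cup V_r\quad(1\le r\le m).
\end{equation}
Rotating $0^{2(m-r)}$ to the front shows that $H_mT$ represents each necklace once. It remains to sweep $H_m$.

Call two words $0s$ and $1s$ \emph{twins}. A \emph{tower} is a finite sequence of families with
\[
S_0=\{\varepsilon\},\qquad S_{j+1}=US_j\cup01S_j',
\]
where each $S_j'\subseteq S_j$ is a union, possibly empty, of sets of twins $\{0s,1s\}$.

\begin{lemma}\label{lem:tower}
For each $1\le r\le m$ there is a tower with $V_r=PS_{r-1}$.
\end{lemma}

\begin{proof}
Put $\tau=100\,0^{2(m-r)}$. For $0\le j<r$, choose $p\in PU^{r-1-j}$ and let $S_j$ consist of the words $s$ of length $2j$ for which $ps\tau$ is canonical. The first piece can end only in the middle of a pair $01$ or at the end of the word. It therefore contains $p$, and it remains a piece for any other choice of $p$. So $S_j$ does not depend on $p$. It follows that $V_r=PS_{r-1}$, and that for $u\in U$ we have $us\in S_{j+1}$ exactly when $s\in S_j$. Also $S_0=\{\varepsilon\}$, since $p\tau$ is a single piece.

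Let $S'_j=\{s:01s\in S_{j+1}\}$, and consider a canonical word $p\,01\,s\,\tau$, now with $p\in PU^{r-2-j}$. Its first piece is $p0$, so it has at least three pieces. Call the next two $1z$ and $w$. The last piece contains $\tau$, so $z$ is a non-empty prefix of $s$. Changing the first bit of $z$ leaves $1z$ a piece. Hence $S'_j$ is a union of sets of twins.

Finally, replace the pair $01$ after $p$ by $00$. If $z$ has no pair $01$, the first three pieces merge into the piece $p\,00\,z\,w$. Otherwise write $z=z'\,01\,z''$ at its first such pair. The first two pieces then become $p\,00\,z'0$ and $1z''$. The latter is a piece because it starts with 1 and is obtained from the piece $1z$ by removing a prefix of even length. In both cases the first piece, which was already a longest one, has grown, and no other has. So $p\,00\,s\,\tau$ is canonical, and $S'_j\subseteq S_j$.
\qed
\end{proof}

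\begin{lemma}\label{lem:gray}
Every family in a tower is sweepable.
\end{lemma}

\begin{proof}
Add an extra first position $y$. We show by induction that $\{0,1\}S_j$ has a sweep from $(y,I)$ to $(J,y)$ with the following property.
\begin{quote}
$(*)$ The successive sets $s_0,s_1,\ldots,s_{2N}$ of entries to the left of $y$ list $S_j$ without repetition, and any twins in $S_j$ occur as $\{s_{2i},s_{2i+1}\}$ for some $i$.
\end{quote}
This suffices. After deleting $y$, a word $s$ is visible exactly when $0s$ or $1s$ was, and by $(*)$ these two intervals of time overlap.

For $j=0$ the single ordering $(y)$ will do. For the step, let $a,b$ be the two new positions. Replace $y$ in the given sweep by the triple $yab$, and replace each swap with $y$ by three swaps that take the other entry across the triple. When $s_i$ stands to the left of the triple and $i$ is even, rearrange the triple by
\begin{equation}\label{eq:triple}
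yab\to ayb\to aby\quad[\;\to bay\to bya\;],
\end{equation}
including the bracketed steps exactly when $s_i\in S'_j$. When $i$ is odd, do the same in reverse. By $(*)$, the words $s_{2i}$ and $s_{2i+1}$ are both in $S'_j$ or both outside it, so these rearrangements fit together. Also $s_{2N}\notin S'_j$, so we go from $(y,a,b,I)$ to $(J,a,b,y)$, as required.

Write the bits in positions $y,a,b$ first. The words $000s$ and $111s$ inherit their intervals of visibility from $0s$ and $1s$. Any other visible set consists of some $s_i$ and one or two entries of the triple. An entry crossing the triple destroys the two such sets for $s_i$ and creates two for $s_{i+1}$. Between these crossings, \eqref{eq:triple} shows the prefixes $100$, $110$, $010$, $011$ for one interval each, and also $001$ and $101$ if $s_i\in S_j'$. So we have a sweep of $\{0,1\}S_{j+1}$.

In the list of sets to the left of $y$, the terms $s=s_{2i}$ and $s'=s_{2i+1}$ become
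\[
00s,\ 10s,\ 11s,\ [\,01s,\ 01s',\,]\ 11s',\ 10s',\ 00s',
\]
and the last term $s=s_{2N}$ becomes $00s,10s,11s$. The twins in $S_{j+1}$ are $\{00s,10s\}$ for $s\in S_j$ and $\{11s,01s\}$ for $s\in S'_j$. Each displayed group has six or eight terms, so $(*)$ holds again.
\qed
\end{proof}

\begin{theorem}\label{thm:all}
For every odd prime $n$ there is a simple monotone symmetric $n$-Venn diagram with crosscut symmetry.
\end{theorem}

\begin{proof}
By \eqref{eq:H} and Lemmas~\ref{lem:tower} and~\ref{lem:gray}, we have $H_r=00H_{r-1}\cup10S\cup11S$ for some sweepable $S$. By Lemma~\ref{lem:stack} and induction, $H_m$ is sweepable. Now apply Lemma~\ref{lem:draw}.
\qed
\end{proof}

\section{Final Thoughts}

Two circles handle $n=2$. Together with Henderson's theorem \cite{He,WW}, Theorem~\ref{thm:all} thus shows that a simple symmetric $n$-Venn diagram with $n\ge2$ exists exactly when $n$ is prime.

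Our proof concerns existence and gives one diagram for each prime. It does not recover the tally of more than $200{,}000$ diagrams reported from the search in \cite{MR12}. It would be interesting to explain that abundance by counting sweeps, and to know whether there is an equally direct construction of diagrams with polar symmetry.

\end{document}
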